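\documentclass[a4paper,reqno,11pt,oneside]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Unbounded Chern numbers for projective threefolds]{Unbounded Chern numbers for diffeomorphic projective threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J30; Secondary 57R20, 57R19, 14E30}
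\keywords{Chern number, projective threefold, cubic form, six-manifold}

\begin{abstract}
We construct infinitely many smooth complex projective rational threefolds which are all diffeomorphic and whose Chern numbers $c_1^3$ are unbounded. This answers a question of Kotschick from 2008 in the negative and disproves a conjecture stated by Schreieder and Tasin. It follows that a linear combination of Chern numbers of smooth projective threefolds is determined up to finite ambiguity by the underlying smooth manifold if and only if it is a combination of $c_1c_2$ and $c_3$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Boundedness problem for Chern numbers}

The Chern numbers of a smooth complex projective variety are defined by means of its complex structure. Hirzebruch \cite{Hir} asked which of their linear combinations depend only on the underlying manifold. Kotschick \cite{Kot08,Kot12} proved that, in dimension at least three, the only oriented diffeomorphism invariants among them are the combinations of the Euler number and the Pontrjagin numbers. He also asked whether the manifold determines the Chern numbers up to finite ambiguity.

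A smooth projective threefold $X$ has three Chern numbers. The number $c_3$ is the Euler number, and $c_1c_2=24\chi(\calO_X)$ is bounded in terms of the Betti numbers by Hodge theory. For threefolds, the question is therefore the following.

\begin{problem}[{\cite[Problem 1]{Kot08}, see also \cite[Question 1.1]{CT}}]\label{problem}
Does $c_1^3$ take only finitely many values on the smooth projective threefolds with a given underlying $6$-manifold?
\end{problem}

Without the K\"ahler condition, even $c_1c_2$ can be unbounded on a fixed $6$-manifold, as LeBrun \cite{LeB} showed. For projective varieties of higher dimension, Schreieder and Tasin settled the question for every individual Chern number.

\begin{thm}[{\cite[Theorem 1]{ST16}}]\label{thm:ST}
In dimension $d\geq 4$, the Chern numbers of smooth projective varieties which are determined up to finite ambiguity by the underlying smooth manifold are exactly $c_d$, $c_1c_{d-1}$ and, if $d=4$, $c_2^2$.
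\end{thm}

Their examples are projective bundles over threefolds, so the method starts in dimension four. This left $c_1^3$ as the only undecided Chern number.

\subsection{Threefolds and their cubic forms}

The known results on Problem~\ref{problem} are affirmative. Several of them involve the cubic form $F_X(\xi)=\xi^3$ on $H^2(X;\ZZ)$.

\begin{thm}[{\cite{CT,ST19,ST20}}]\label{thm:known}
On a fixed $6$-manifold $M$, the number $c_1^3$ is bounded on the projective structures $X$ satisfying any one of the following conditions:
\begin{itemize}
\item $K_X$ is nef (\cite[Theorem 1.2]{CT}; see \cite{Kot08} for ample $K_X$);
\item $M$ is spin (\cite{ST19});
\item $X$ is a Mori fibre space (\cite[Theorem 1]{ST20});
\item $F_X$ has nonzero discriminant, and $X$ maps onto a minimal model or a Mori fibre space by divisorial contractions to points and blow-downs to smooth curves in smooth loci (\cite[Corollary 1.5]{CT}, \cite[Theorem 3]{ST20}).
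\end{itemize}
\end{thm}

In addition, Cascini and Chen \cite{CC} bounded, in terms of $b_2(X)$, the change of $c_1^3$ under each flip in a minimal model program of $X$. An affirmative answer to Problem~\ref{problem} is stated as a conjecture in \cite[Section 1]{ST20}. See \cite{BCT} for a recent survey.

The last case of Theorem~\ref{thm:known} rests on the fact that a nonsingular cubic form can be written as the cubic form of a blow-up in only finitely many inequivalent ways \cite[Theorem 3.1]{CT}. Cascini and Tasin observed that this can fail for singular cubic forms. Such forms arise when $H^2(X)$ contains a \emph{square vanishing element} (s.v.e.), that is, a nonzero class whose square is zero.

Square vanishing elements are the main tool in the classification of Fano Bott manifolds by Higashitani and Kurimoto \cite{HK}. They take a tower apart one stage at a time and use s.v.e.\ to find the stages that can be removed. The cohomology ring may allow two ways of removing a stage, and an explicit substitution of generators then identifies the two results \cite[Lemma 3.3]{HK}. This ambiguity for towers of $\PP^1$-bundles has a parallel for towers of blow-ups. In our towers, an s.v.e.\ produces infinitely many ways of removing the last stage, and these belong to different complex structures.

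\subsection{Main Result}

\begin{thm}[Main Result]\label{thm:main}
There are smooth complex projective rational threefolds $X_n$ $(n\geq 0)$ and a positive integer $N$ with the following properties:
\begin{itemize}
\item[(1)] $c_1^3(X_n)=c_1^3(X_0)-4n$ for every $n$;
\item[(2)] if $N$ divides $n$, then there is an orientation-preserving diffeomorphism between $X_n$ and $X_0$.
\end{itemize}
In particular, $c_1^3$ is unbounded on the projective structures of a fixed closed simply connected $6$-manifold.
\end{thm}

Thus Problem~\ref{problem} has a negative answer. Together with Theorem~\ref{thm:ST}, this decides Kotschick's question for each individual Chern number in each dimension. For linear combinations we obtain the following.

\begin{cor}\label{cor:main}
A linear combination of Chern numbers of smooth projective threefolds is determined up to finite ambiguity by the underlying smooth manifold if and only if it is a linear combination of $c_1c_2$ and $c_3$.
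\end{cor}

The threefold $X_n$ is obtained from a fixed quadric surface fibration $Y\to\PP^1$ by blowing up a line and then a rational curve of degree $n+1$ in the same fibre. The fibre class is an s.v.e., and it allows us to match the cubic forms of $X_n$ and $X_0$. The resulting isomorphism does not preserve $p_1$. We correct it by means of a class supported on a specially constructed singular fibre of $Y$.

\subsection{Structure of the paper}

Section~\ref{sec:pre} collects the standard facts that we use. In Section~\ref{sec:deg}, we construct the singular fibre and compute two intersection numbers on it (Proposition~\ref{prop:numbers}). In Section~\ref{sec:tower}, we define $Y$ and $X_n$ and describe their invariants. In Section~\ref{sec:op}, we introduce three operations on the second cohomology and combine them into an isomorphism of these invariants (Proposition~\ref{prop:g}). Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

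\section{Preliminaries}\label{sec:pre}

This section contains the formulas for blow-ups, the facts on torus quotients needed in Section~\ref{sec:deg}, and a criterion for two rational threefolds to be diffeomorphic. All varieties are complex.

\subsection{Cubic forms and blow-ups}

For a smooth projective threefold $X$ and $\xi\in H^2(X;\QQ)$, we write
\[
F_X(\xi)=\xi^3,\qquad p_X(\xi)=p_1(X)\cdot\xi,
\]
where $p_1=c_1^2-2c_2$. We use the same letter for a divisor and its class.

\begin{lem}[{cf.\ \cite[Proposition 14]{OV}}]\label{lem:blowup}
Let $\sigma:X'\to X$ be the blow-up of a smooth rational curve $C$, with exceptional divisor $E$. Let $\nu=c_1(X)\cdot C-2$ be the degree of the normal bundle of $C$. Then $H^2(X';\ZZ)=H^2(X;\ZZ)\oplus\ZZ E$, $b_3(X')=b_3(X)$, $c_1(X')=c_1(X)-E$, and
\begin{align*}
F_{X'}(\xi+uE)&=F_X(\xi)-u^2\bigl(3\,\xi\cdot C+\nu u\bigr),\\
p_{X'}(\xi+uE)&=p_X(\xi)-\bigl(3\,\xi\cdot C+\nu u\bigr).
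\end{align*}
\end{lem}

The last two formulas restate the usual identities $E\cdot\xi^2=0$, $E^2\cdot\xi=-\xi\cdot C$, $E^3=-\nu$ and $p_1(X')=\sigma^*p_1(X)+E^2-2\sigma^*[C]$.

\subsection{Quotients by a torus}\label{sec:git}

We refer to \cite[Chapter 14]{CLS}. Let $T=(\CC^*)^r$ act diagonally on $\CC^m$, let $Z\subset\CC^m$ be an invariant closed subvariety, and let $\theta\in\ZZ^r$ be a character. For $q\in Z$, let $C(q)\subset\RR^r$ be the cone generated by the weights of the nonzero coordinates of $q$. The semistable locus is
\[
Z^\theta=\{q\in Z:\theta\in C(q)\}.
\]
Suppose that $\theta$ is an interior point of $C(q)\subset\RR^r$ for all $q\in Z^\theta$. Then $T$ acts on $Z^\theta$ with finite stabilizers, and the geometric quotient $Z^\theta/T$ is projective over $\Spec\CC[Z]^T$. Each character defines a $\QQ$-line bundle on the quotient, and the one defined by $\theta$ is relatively ample.

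If $Z^\theta$ is smooth and the action is generically free, then the quotient is an orbifold which is smooth at the free orbits. An orbit along which invariant divisors meet transversally contributes the reciprocal of the order of its stabilizer to their intersection number.

\subsection{Diffeomorphism lemma}

By the theorem of Wall \cite{Wall} and Jupp \cite{Jupp} (see also \cite[Section 1]{OV}), a closed oriented simply connected smooth $6$-manifold with torsion-free homology is determined up to orientation-preserving diffeomorphism by $b_3$ and the group $H^2$, equipped with the trilinear cup form, the linear form $p_1$ and the class $w_2\in H^2/2H^2$.

\begin{lem}\label{lem:diffeo}
Let $X$ and $X'$ be smooth projective rational threefolds with $b_3(X)=b_3(X')$. Suppose that there is an isomorphism $g:H^2(X;\ZZ)\to H^2(X';\ZZ)$ such that
\[
F_{X'}\circ g=F_X,\qquad p_{X'}\circ g=p_X,\qquad g(c_1(X))\equiv c_1(X')\pmod 2.
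\]
Then there is an orientation-preserving diffeomorphism between $X$ and $X'$.
\end{lem}

\begin{proof}
The fundamental group and the torsion subgroup of $H^3$ are birational invariants of smooth projective varieties; for the latter, see \cite[Proposition 1]{AM}. Both are therefore trivial for $X$ and $X'$. By Poincar\'e duality and the universal coefficient theorem, all homology groups are torsion-free. A cubic form determines its trilinear form, and $w_2$ is the reduction of $c_1$. Hence the theorem of Wall and Jupp applies.
\end{proof}

\section{A degeneration of quadric surfaces and its intersection numbers}\label{sec:deg}

Put $Q=\PP^1\times\PP^1$. In this section we construct a degeneration of $Q$ whose total space has isolated singularities and whose central fibre has two components. One component $B$ satisfies $B^3=0$ and $p_1\cdot B\neq0$.

\subsection{The degeneration}

Let $T=(\CC^*)^3$ act on $\CC^7$ with the following coordinates and weights:
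\[
\begin{array}{ccccccc}
x_0&x_1&y_0&y_1&z&a&b\\ \hline
1&1&0&0&2&0&0\\
0&0&1&1&2&0&0\\
0&1&0&1&6&3&-1
\end{array}
\]
The polynomial
\begin{equation}\label{eq:G}
G=a\,x_0^2y_0^2-x_1y_1(x_1y_0+x_0y_1)-b^3z
\end{equation}
is irreducible and homogeneous of weight $(2,2,3)$. Let $Z=\{G=0\}$ and $\theta=(2,2,3)$. These data are symmetric under exchanging $x_i$ with $y_i$, together with the first two factors of $T$.

\begin{lem}\label{lem:stable}
The set $Z^\theta$ is the complement in $Z$ of the five subspaces
\begin{equation}\label{eq:unstable}
\begin{gathered}
\{x_0=x_1=0\},\quad\{y_0=y_1=0\},\quad\{x_0=y_0=b=0\},\\
\{x_1=z=a=0\},\quad\{y_1=z=a=0\}.
\end{gathered}
\end{equation}
For every $q\in Z^\theta$, the character $\theta$ is an interior point of $C(q)$.
\end{lem}

\begin{proof}
Let $q\in Z$. If $x_0=x_1=0$, then $b^3z=0$ by \eqref{eq:G}. But an expression of $\theta$ as a nonnegative combination of the weights of $y_0,y_1,z,a,b$ must use $z$ with coefficient $1$, and so must also use $b$. Hence $\theta\notin C(q)$.

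Write $(w_1,w_2,w_3)$ for the coordinates on $\RR^3$. If $x_0=y_0=b=0$, then $w_3-w_1-w_2\geq0$ on $C(q)$. If $x_1=z=a=0$, then $w_2-w_3\geq0$ on $C(q)$. Both functions take the value $-1$ at $\theta$. By symmetry, $Z^\theta$ misses all five subspaces.

Conversely, suppose that $q$ lies in none of them. Then $C(q)$ contains vectors of the forms $(1,0,*)$ and $(0,1,*)$, and hence one of the form $(2,2,*)$.
\begin{itemize}
\item The cone $C(q)$ contains $(2,2,s)$ for some $s<3$. This is clear if $b\neq0$. Otherwise $x_0\neq0$ or $y_0\neq0$, and we can take $s\leq2$.
\item The cone $C(q)$ contains $(2,2,s)$ for some $s>3$. This is clear if $a\neq0$ or $z\neq0$. Otherwise $x_1y_1\neq0$, and we can take $s=4$.
\end{itemize}
So $C(q)$ contains a neighbourhood of $\theta$ in the plane $w_1=w_2$, as well as vectors on both sides of this plane. Thus $\theta$ is an interior point.
\end{proof}

Let $W=Z^\theta/T$. The invariant monomials are the powers of $t=ab^3$, so we obtain a projective morphism $t:W\to\CC$. Put
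\[
A=\{a=0\}\subset W,\qquad B=\{b=0\}\subset W.
\]

\begin{lem}\label{lem:W}
The threefold $W$ has the following properties.
\begin{itemize}
\item[(1)] Over $\CC^*$, it is isomorphic to $Q\times\CC^*$, and $\theta$ restricts to $\calO(2,2)$.
\item[(2)] The central fibre is $A+3B$, and $A$ and $B$ are irreducible.
\item[(3)] The variety $Z^\theta$ is smooth, and $T$ acts freely outside five orbits. In particular, $W$ is smooth outside a set $S\subset B$ of five points.
\end{itemize}
\end{lem}

\begin{proof}
(1) Where $t\neq0$, we use the third factor of $T$ to set $b=1$. Then $a=t$, the equation $G=0$ determines $z$, and only the first two subspaces in \eqref{eq:unstable} are relevant. What remains is the usual presentation of $Q\times\CC^*$.

(2) The polynomial $G|_{a=0}$ is linear in $z$, and $G|_{b=0}$ is linear in $a$. In both cases the two coefficients are coprime, so the polynomial is irreducible. The fibre is $A+3B$ because $t=ab^3$.

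(3) We have $\partial G/\partial z=-b^3$ and $\partial G/\partial a=x_0^2y_0^2$. Suppose that both vanish at a point of $Z^\theta$. By symmetry we may assume that $b=x_0=0$. Then $x_1y_0\neq0$ by \eqref{eq:unstable}, so $\partial G/\partial y_1=-x_1^2y_0\neq0$. Hence $Z^\theta$ is smooth.

Suppose that $(\tau_1,\tau_2,\tau_3)\neq(1,1,1)$ fixes a point of $Z^\theta$. Since $(x_0,x_1)\neq0$ and $(y_0,y_1)\neq0$, we have $\tau_3\neq1$. It follows that $b=x_0x_1=y_0y_1=0$. The case $x_0=y_0=0$ is excluded by \eqref{eq:unstable}, and three cases remain.
\begin{itemize}
\item If $x_1=y_1=0$, then $G=0$ gives $a=0$, and so $z\neq0$. These points form one orbit.
\item If $x_0=y_1=0$, then $\tau_1=\tau_3^{-1}$ and $\tau_2=1$. The coordinates $a$ and $z$ are multiplied by $\tau_3^3$ and $\tau_3^4$, so exactly one of them is nonzero. This gives two orbits, with stabilizers of orders $3$ and $4$, respectively.
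\item The case $y_0=x_1=0$ is symmetric to the previous one. \qedhere
\end{itemize}
\end{proof}

\subsection{Intersection numbers on $B$}

Let $h_1,h_2,\beta\in H^2(W;\QQ)$ be the classes of the characters $(1,0,0)$, $(0,1,0)$, $(0,0,-1)$, and put $h=h_1+h_2$. The divisors of $x_0,x_1,y_0,y_1,z,a,b$ have the classes
\begin{equation}\label{eq:classes}
h_1,\quad h_1-\beta,\quad h_2,\quad h_2-\beta,\quad 2h-6\beta,\quad -3\beta,\quad\beta,
\end{equation}
and the weight of $G$ has the class $2h-3\beta$. For $\gamma\in H^4(W;\QQ)$, we write $\gamma\cdot B$ for its value on the compact surface $B$.

\begin{prop}\label{prop:numbers}
We have $\beta^2\cdot B=0$. Moreover, there is a class $P\in H^4(W;\QQ)$ which restricts to $p_1(W\setminus S)$ and satisfies $P\cdot B=2$.
\end{prop}

\begin{proof}
\textbf{(The first step)}: Consider the locus $x_0=a=b=0$ in $Z^\theta$. There $x_1y_0\neq0$ by \eqref{eq:unstable}. The equation $G=0$ gives $y_1=0$, and then $z\neq0$. This is a single orbit, with stabilizer of order $4$. Since $\partial G/\partial y_1\neq0$ along it, the other six coordinates are local coordinates on $Z$, and the intersection is transversal. Thus $h_1(-3\beta)\cdot B=1/4$. By symmetry,
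\begin{equation}\label{eq:hb}
h_1\beta\cdot B=h_2\beta\cdot B=-\frac1{12},\qquad h\beta\cdot B=-\frac16.
\end{equation}

\textbf{(The second step)}: Consider the locus $z=a=b=0$ in $Z^\theta$. There $x_1y_1\neq0$ and $(x_0,y_0)\neq0$ by \eqref{eq:unstable}, and $x_1y_0+x_0y_1=0$. This is the free orbit through $(x_0,x_1,y_0,y_1)=(1,1,1,-1)$. At this point $\partial G/\partial y_1=1$, so the intersection is again transversal. By \eqref{eq:hb},
\[
1=(2h-6\beta)(-3\beta)\cdot B=1+18\,\beta^2\cdot B.
\]
Hence $\beta^2\cdot B=0$.

\textbf{(The third step)}: On $W\setminus S$, the Euler sequence and the normal sequence of $Z$ give an isomorphism of smooth complex vector bundles
\[
T_{W\setminus S}\oplus\underline{\CC}^3\oplus L_G\;\cong\; L_1\oplus\cdots\oplus L_7.
\]
Here $L_1,\dots,L_7$ are the line bundles with the classes \eqref{eq:classes}, and $L_G$ has the class $2h-3\beta$. So $p_1(W\setminus S)$ is the restriction of
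\[
P=\sum_{i=1}^2\bigl(h_i^2+(h_i-\beta)^2\bigr)+(2h-6\beta)^2+9\beta^2+\beta^2-(2h-3\beta)^2.
\]
Neither the pair $x_0,x_1$ nor the pair $y_0,y_1$ has a common zero, so $h_i(h_i-\beta)=0$. Thus $h_i^2+(h_i-\beta)^2=\beta^2$, and
\[
P=39\beta^2-12h\beta.
\]
The first two steps now give $P\cdot B=2$.
\end{proof}

\begin{rem}
The following description is not needed below, but it explains the weights. Let $x,y$ be affine coordinates on $Q$. Take the weighted blow-up of $Q\times\CC$ at the origin, with weights $(1,1,6)$ in the coordinates $(x,\,y,\,t-xy(x+y))$. Its exceptional divisor has cube $1/6$. The threefold $W$ is a small modification of this blow-up along the two lines of the central quadric through the origin. Each line lowers the cube by $1/(3\cdot4)$, and $\frac16-\frac1{12}-\frac1{12}=0$.
\end{rem}

\section{Towers over a quadric fibration and their cohomology rings}\label{sec:tower}

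We now insert the degeneration of Section~\ref{sec:deg} into a pencil of quadrics. This gives the threefold $Y$, from which each $X_n$ is obtained by two blow-ups.

\subsection{The quadric fibration}

\begin{prop}\label{prop:Y}
There are a smooth projective rational threefold $Y$, a morphism $\pi:Y\to\PP^1$ with general fibre $Q$, a linear form $\mu$ on $H^2(Y;\QQ)$ and a class $\varphi\in\ker\mu$ with the following properties:
\begin{itemize}
\item[(1)] each $\xi\in H^2(Y;\QQ)$ has bidegree $(\mu(\xi),\mu(\xi))$ on a general fibre;
\item[(2)] $\varphi\cdot\xi\cdot\eta=0$ for all $\xi,\eta\in\ker\mu$;
\item[(3)] $p_Y(\varphi)=2$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{(The first step)}: We construct $Y$. Choose distinct complex numbers $\alpha_0,\dots,\alpha_3$ and let
\[
R=\Bigl\{\sum_{i=0}^3(t_0+\alpha_it_1)s_i^2=0\Bigr\}\subset\PP^1\times\PP^3 .
\]
This is the blow-up of $\PP^3$ along a smooth intersection of two quadrics. Its second cohomology is generated by the hyperplane class $H$ of $\PP^3$ and the fibre class of $R\to\PP^1$. Put $t=t_1/t_0$, let $R_0\cong Q$ be the fibre over $t=0$, and let $\Delta$ be a small disc around $0$. The substitution $s_i\mapsto\sqrt{1+\alpha_it}\,s_i$ identifies $R|_\Delta$ with $Q\times\Delta$, and $H$ with $\calO(1,1)$.

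Let $\rho:\widetilde W\to W$ be a resolution obtained by blow-ups with centres over $S$, and let $U=\widetilde W|_\Delta$. By Lemma~\ref{lem:W}(1), both $U$ and $R$ are identified with $Q\times(\Delta\setminus\{0\})$ over the punctured disc. We glue them along this set:
\[
Y=(R\setminus R_0)\cup U.
\]
This is a compact complex manifold with a holomorphic map $\pi:Y\to\PP^1$.

\textbf{(The second step)}: We show that $Y$ is projective and rational. Pull back a sufficiently large and divisible multiple of $\theta$ to $\widetilde W$ and subtract a suitable $\rho$-exceptional divisor. This gives a line bundle on $\widetilde W$ which is relatively ample over $\CC$ and restricts to $\calO(m,m)$ on $Q\times\CC^*$, for some $m>0$. It therefore glues with $\calO(mH)$ to a line bundle $L$ on $Y$.

Relative ampleness is local on the base, so $L$ is $\pi$-ample. For large $r$, the manifold $Y$ then embeds in $\PP(\pi_*L^{r})$. The sheaf $\pi_*L^{r}$ on $\PP^1$ is coherent, hence algebraic by GAGA, and so $Y$ is projective.

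The gluing is induced by a birational map $\widetilde W\dashrightarrow Q\times\CC$, so $Y$ is bimeromorphic to $R$. Since both are projective, they are birational. Hence $Y$ is rational.

\textbf{(The third step)}: We verify (1)--(3). Since $H^1(R_0)=0$, the Gysin sequence gives $H^2(R\setminus R_0;\QQ)=\QQ H$. Define $\mu$ by
\[
\xi|_{R\setminus R_0}=\mu(\xi)H.
\]
Then (1) holds, and $\ker\mu$ is the image of
\[
H^2\bigl(Y,Y\setminus\pi^{-1}(0);\QQ\bigr)\cong H_4\bigl(\pi^{-1}(0);\QQ\bigr).
\]
So $\ker\mu$ is spanned by the components of $\pi^{-1}(0)$. Let $f$ be the fibre class, and let $\varphi$ be the class of the $\QQ$-divisor $\rho^*B$. By Lemma~\ref{lem:W}(2), $\ker\mu$ is spanned by $\varphi$, $f$ and the $\rho$-exceptional divisors.

The class $\varphi$ restricts to zero on a general fibre. Since $\varphi|_U=\rho^*\beta$ and $S$ is finite, it also restricts to zero on $\rho^{-1}(S)$. Finally, $\varphi^3=\beta^2\cdot B=0$ by the projection formula and Proposition~\ref{prop:numbers}. This proves (2).

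The class $\delta=p_1(U)-\rho^*P\in H^4(U;\QQ)$ vanishes outside $\rho^{-1}(S)$, so it is Poincar\'e dual to a $2$-cycle in the compact set $\rho^{-1}(S)$. The value of $\delta$ on $\rho^*B$ is the degree of $\varphi$ on this $2$-cycle, which is zero. Hence $p_Y(\varphi)=P\cdot B=2$.
\end{proof}

We fix $Y$ from now on. A general fibre has trivial normal bundle and signature zero. Together with Proposition~\ref{prop:Y}(1), this gives
\begin{equation}\label{eq:f}
f^2=0,\qquad f\cdot\xi^2=2\mu(\xi)^2,\qquad p_Y(f)=0,\qquad\mu(f)=0,\qquad \mu(c_1(Y))=2.
\end{equation}
In particular, $f$ is an s.v.e.\ whose quadratic form $f\cdot\xi^2$ has rank one.

\subsection{The towers}

Fix a general fibre $\PP^1\times\PP^1$ of $\pi$ and the line $\Gamma=\{1\}\times\PP^1$ in it. For $n\geq0$, let $C_n$ be the graph of the map $\PP^1\to\PP^1$, $s\mapsto s^n$, in the same fibre. It is a smooth rational curve which meets $\Gamma$ transversally at one point, and
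\[
\xi\cdot\Gamma=\mu(\xi),\qquad \xi\cdot C_n=(n+1)\mu(\xi)\qquad\text{for }\xi\in H^2(Y;\QQ).
\]

\begin{defi}
Let $Y'\to Y$ be the blow-up of $\Gamma$, with exceptional divisor $D$. Let $X_n\to Y'$ be the blow-up of the strict transform $C_n'$ of $C_n$, with exceptional divisor $E$.
\end{defi}

Each $X_n$ is a smooth projective rational threefold. By pulling back, we identify all the groups $H^2(X_n;\ZZ)$ with the one lattice
\[
\Lambda=H^2(Y;\ZZ)\oplus\ZZ D\oplus\ZZ E.
\]
We write elements of $\Lambda_\QQ=\Lambda\otimes\QQ$ as $w=(\xi,v,u)=\xi+vD+uE$. We abbreviate $\mu=\mu(\xi)$, $F_n=F_{X_n}$ and $P_n=p_{X_n}$.

\begin{lem}\label{lem:inv}
The number $b_3(X_n)$ and the element $c_1(X_n)=(c_1(Y),-1,-1)$ of $\Lambda$ do not depend on $n$. With $\ell_n=3(n+1)\mu+3v+(2n-1)u$, we have
\begin{equation}\label{eq:FP}
F_n(w)=\xi^3-3\mu v^2-u^2\ell_n,\qquad P_n(w)=p_Y(\xi)-3\mu-\ell_n.
\end{equation}
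\end{lem}

\begin{proof}
The normal bundle of $\Gamma$ has degree $0$ by \eqref{eq:f}. Since $D\cdot C_n'=1$, we have $(\xi+vD)\cdot C_n'=(n+1)\mu+v$. In particular, $c_1(Y')\cdot C_n'=2n+1$, so the normal bundle of $C_n'$ has degree $2n-1$. Now apply Lemma~\ref{lem:blowup} twice.
\end{proof}

\section{Three operations on the second cohomology}\label{sec:op}

In this section we transform the pair $(F_0,P_0)$ into $(F_{3k},P_{3k})$. The first operation matches the cubic forms modulo $\mu^2$. The second corrects the Pontrjagin class, and the third removes the remaining multiple of $\mu^2$.

\begin{defi}[Three operations on $\Lambda_\QQ$]
For $k,j\in\QQ$ and a linear form $\lambda$ on $\Lambda_\QQ$ with $\lambda(f)=0$, we define
\begin{align*}
&\textbf{(Op1)}:&\Phi_k(\xi,v,u)&=\bigl(\xi,\ v+2ku+(4k^2+k)\mu,\ u-2k\mu\bigr),\\
&\textbf{(Op2)}:&\Psi_j(w)&=w+j\mu\,\varphi,\\
&\textbf{(Op3)}:&\Theta_\lambda(w)&=w+\lambda(w)f.
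\end{align*}
\end{defi}

Each of these maps is unipotent, preserves $\mu$ and fixes $f$. Below we treat $k$ and $j$ as indeterminates and define $F_{3k}$ and $P_{3k}$ by \eqref{eq:FP}. Congruences are taken in the ring of polynomials in $k$, $j$ and $w$ with rational coefficients.

\begin{lem}\label{lem:op}
The following identities hold.
\begin{itemize}
\item[(1)] $F_0\circ\Phi_k\equiv F_{3k}\pmod{\mu^2}$ and $P_0\circ\Phi_k=P_{3k}-(12k^2-4k)\mu$.
\item[(2)] $F_0\circ\Psi_j\equiv F_0\pmod{\mu^2}$ and $P_0\circ\Psi_j=P_0+2j\mu$.
\item[(3)] $F_n(w+sf)=F_n(w)+6s\mu^2$ and $P_n(w+sf)=P_n(w)$ for all $n$ and $s$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Write $\Phi_k(w)=(\xi,v',u')$ and $c=12k^2-4k$. Then
\begin{align*}
\ell_0\circ\Phi_k&=3\mu+3v'-u'\\
&=(12k^2+5k+3)\mu+3v+(6k-1)u=\ell_{3k}+c\mu.
\end{align*}
This gives the formula for $P_0\circ\Phi_k$. Modulo $\mu^2$, we have
\begin{align*}
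3\mu v'^2&\equiv3\mu v^2+\mu\,(12k\,uv+12k^2u^2),\\
u'^2(\ell_{3k}+c\mu)&\equiv u^2\ell_{3k}+\mu\bigl(cu^2-12k\,uv-4k(6k-1)u^2\bigr).
\end{align*}
Since $12k^2+c-4k(6k-1)=0$, the right-hand sides add up to $3\mu v^2+u^2\ell_{3k}$. This gives the congruence.

(2) By Proposition~\ref{prop:Y}(2), the quadratic form $\xi\mapsto\varphi\cdot\xi^2$ vanishes on $\ker\mu$, so it is divisible by $\mu$. Therefore
\[
(\xi+j\mu\varphi)^3\equiv\xi^3+3j\mu\,(\varphi\cdot\xi^2)\equiv\xi^3\pmod{\mu^2}.
\]
The other terms of $F_0$ are unchanged. The second formula follows from $p_Y(\varphi)=2$.

(3) This follows from \eqref{eq:f} and \eqref{eq:FP}.
\end{proof}

\begin{ex}
For $k=1$ we have $v'=v+2u+5\mu$ and $u'=u-2\mu$. The congruence in Lemma~\ref{lem:op}(1) comes from the identity
\[
3\mu v'^2+u'^2(3\mu+3v'-u')=3\mu v^2+u^2(12\mu+3v+5u)+\mu^2(42v+155\mu).
\]
The error in the Pontrjagin class is $-8\mu$, and $\Psi_4$ cancels it.
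\end{ex}

\begin{prop}\label{prop:g}
There are linear maps $g_k:\Lambda_\QQ\to\Lambda_\QQ$, whose matrix entries are polynomials in $k$ with rational coefficients, such that
\[
g_0=\id,\qquad\det g_k=1,\qquad F_0\circ g_k=F_{3k},\qquad P_0\circ g_k=P_{3k}.
\]
\end{prop}

\begin{proof}
Put $g_k'=\Psi_{6k^2-2k}\circ\Phi_k$. By Lemma~\ref{lem:op}(1) and (2), we have $P_0\circ g_k'=P_{3k}$ and
\begin{equation}\label{eq:lambda}
F_{3k}(w)-F_0(g_k'w)=6\mu^2\lambda_k(w),
\end{equation}
where $\lambda_k(w)$ is linear in $w$ and polynomial in $k$. Since $g_0'=\id$, we have $\lambda_0=0$.

The map $g_k'$ fixes $f$ and preserves $\mu$. By Lemma~\ref{lem:op}(3), the left-hand side of \eqref{eq:lambda} does not change when $w$ is replaced by $w+f$. Hence $\lambda_k(f)=0$, and we may define
\[
g_k=g_k'\circ\Theta_{\lambda_k},\qquad\text{so that}\qquad g_k(w)=g_k'(w)+\lambda_k(w)f.
\]
This is a product of three unipotent maps, and $g_0=\id$. By Lemma~\ref{lem:op}(3) and \eqref{eq:lambda},
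\[
F_0(g_kw)=F_0(g_k'w)+6\mu^2\lambda_k(w)=F_{3k}(w),
\]
and likewise $P_0(g_kw)=P_0(g_k'w)=P_{3k}(w)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to compute $c_1^3(X_n)$ and to choose $k$ so that $g_k$ respects the lattice $\Lambda$ and the class $w_2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) At $w=c_1(X_n)$ we have $\mu=2$ and $v=u=-1$. So $\ell_n=6(n+1)-3-(2n-1)=4n+4$, and \eqref{eq:FP} gives
\[
c_1^3(X_n)=c_1^3(Y)-10-4n.
\]

(2) Fix a $\ZZ$-basis of $\Lambda$. By Proposition~\ref{prop:g}, the entries of $g_k-\id$ are polynomials in $k$ with rational coefficients and without constant term. Let $d>0$ be a common denominator of all their coefficients, and put $N=6d$.

Suppose that $N$ divides $n$, and write $n=3k$. Then $2d$ divides $k$, so all entries of $g_k-\id$ are even integers. Since $\det g_k=1$, the map $g_k$ is an isomorphism
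\[
H^2(X_n;\ZZ)=\Lambda\longrightarrow\Lambda=H^2(X_0;\ZZ)
\]
which is the identity modulo $2$. By Lemma~\ref{lem:inv}, we have $g_k(c_1(X_n))\equiv c_1(X_0)\pmod2$ and $b_3(X_n)=b_3(X_0)$. By Proposition~\ref{prop:g}, the map $g_k$ preserves the cubic forms and the Pontrjagin classes. Lemma~\ref{lem:diffeo} now gives the required diffeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The integers $c_1c_2$ and $c_3$ are bounded in terms of the Betti numbers, so each combination of them takes finitely many values on a fixed manifold. On the diffeomorphic threefolds $X_0,X_N,X_{2N},\dots$, the numbers $c_1c_2=24$ and $c_3$ are constant, while $c_1^3$ tends to $-\infty$. Hence every combination in which $c_1^3$ has a nonzero coefficient is unbounded.
\end{proof}

\begin{rem}
The manifold underlying $X_0$ is not spin, since $c_1$ has degree $1$ on a fibre of $E\to C_0'$. Its cubic form has discriminant zero, since $f^2=0$. Both facts are in accordance with Theorem~\ref{thm:known}. Our examples are rational, and their Chern numbers $c_1^3$ are unbounded from below. They do not decide whether $c_1^3$ is bounded from above on each $6$-manifold, or whether Problem~\ref{problem} has an affirmative answer for threefolds which are not uniruled.
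\end{rem}

\end{document}
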